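# Geometric consistency of the Batyrev–Manin–Malle conjecture for stacks and for Campana orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The conjecture of Darda and Yasuda on rational points of Deligne–Mumford stacks unifies the conjectures of Manin and Malle. Its first assertion is that the points coming from all breaking morphisms form a thin set. We prove this for nef and big raised line bundles with positive $a$-invariant, in every dimension and with arbitrary stabilizers. We also prove the corresponding statement for klt Campana orbifolds. The proof builds on Sengupta's observation that the adjoint minimal model program contracts the ramification divisors of a rigid cover.

## 1. Introduction

### 1.1 The two settings

Let $F$ be a field of characteristic $0$ with algebraic closure $k$.

**(S) Stacks [DY].** A *nice stack* $\mathcal X$ is a smooth, separated, geometrically irreducible Deligne–Mumford stack with projective coarse space $X$. Its *sectors* are the connected components of the stack $J_0\mathcal X$ of pairs $(x,\ \gamma\colon\hat{\mathbb Z}(1)\to\operatorname{Aut}x)$. A sector is *twisted* if $\gamma\neq1$. If $\gamma(\zeta)$ acts on local coordinates $x_i$ by $\zeta^{w_i}$ with $0\le w_i<1$, its *age* is $\sum w_i$. Our sign convention is that, along a stacky curve through this sector, $x_i$ has order $\equiv w_i \pmod{\mathbb Z}$ in a parameter of the coarse curve.

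Put $N^1_{\rm orb}=N^1(X)\oplus\mathbb R^{\{\text{twisted sectors}\}}$. We write its elements as $\theta=(\theta_0,(\theta_s))$, with $\theta_s=0$ for the untwisted sector. The degree of $\theta$ on a stacky curve $\mathcal C$ mapping representably to $\mathcal X_k$ is $\theta_0\cdot\mathcal C+\sum_p\theta_{s(p)}$, where $s(p)$ is the sector at $p$. The cone $\overline{\rm Eff}_{\rm orb}$ consists of the classes of nonnegative degree on general members of all covering families. Put $K_{\rm orb}=(K_{\mathcal X},(\operatorname{age}s-1))$.

A *raised line bundle* $(L,c)$ is a line bundle together with a real function $c$ on the twisted sectors. It is *big* if its class is interior to $\overline{\rm Eff}_{\rm orb}$. We call it *nef* if $L$ is nef and $c\ge0$. Define
$$a(\mathcal X)=\inf\{t: K_{\rm orb}+t(L,c)\in\overline{\rm Eff}_{\rm orb}\}.$$
Let $b(\mathcal X)$ be the codimension of the minimal face containing $K_{\rm orb}+a(\mathcal X)(L,c)$.

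A *test map* is a representable morphism $f\colon\mathcal Y\to\mathcal X$ of nice stacks that is generically finite onto its image. The invariants of $\mathcal Y$ are computed with $(f^*L,f^*c)$.

**(C) Campana orbifolds [PSTV].** Here $\mathcal X=X$ is a smooth projective geometrically integral variety with a strict normal crossings divisor $\Delta=\sum(1-1/m_i)D_i$, where $m_i\in\mathbb Z_{\ge1}$. The invariants of a line bundle $L$ are defined as above, with $N^1_{\rm orb}=N^1(X)$, the usual pseudo-effective cone, and $K_{\rm orb}=K_X+\Delta$.

A test map is an orbifold morphism $f\colon(Y,\Delta_Y)\to(X,\Delta)$ that is generically finite onto its image. Being an orbifold morphism means that $f(Y)\not\subset\operatorname{Supp}\Delta$ and that $m_E\operatorname{ord}_E(f^*D_i)\ge m_i$ for every component $E$ of $f^*D_i$. Here $m_E$ is the multiplicity of $E$ in $(Y,\Delta_Y)$.

In both settings a test map is *breaking* if the pulled-back class is big and $(a(\mathcal Y),b(\mathcal Y))>(a(\mathcal X),b(\mathcal X))$ lexicographically. A set of $F$-points is *thin* if it is covered by the images of the $F$-points under finitely many representable morphisms from integral stacks of finite type, each generically finite onto its image and not birational.

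### 1.2 Previous results

The first assertion of [DY, Conjecture 9.10] is that the points coming from all breaking maps form a thin set. Darda and Yasuda single this out as a problem in its own right. The best results I know are the following.

* For **varieties** with $L$ nef and big, it is a theorem of Lehmann, Sengupta and Tanimoto [LST], building on [LTT], [HJ], [LT] and [Sen].
* For the **zero-dimensional stacks** $BG$, Loughran and Santens proved that the breaking cocycles form a thin set [LS, Theorem 1.12].
* **Without nefness it is false.** Lehmann and Tanimoto [LT2] constructed a threefold with $-K_X$ big on which the subvarieties of larger $a$-invariant carry a non-thin set of points.

I know of no general result for positive-dimensional stacks with nontrivial stabilizers, or for $\Delta\ne0$.

### 1.3 New results

**Theorem A.** *In setting (S) or (C), suppose that the polarization is nef and big and that $a(\mathcal X)>0$. There are a dense open $\mathcal U\subset\mathcal X$ and a connected finite étale Galois cover $\hat V\to\mathcal U$ such that every test map $f\colon\mathcal Y\to\mathcal X$ whose image meets $\mathcal U$ satisfies:*

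1. *$a(\mathcal Y)\le a(\mathcal X)$;*
2. *if equality holds and $\mathcal Y\times_{\mathcal X}\hat V$ is connected, then $b(\mathcal Y)\le b(\mathcal X)$.*

**Corollary B.** *Under the same hypotheses, the union of the sets $f(\mathcal Y(F))$ over all breaking maps is thin.*

*Proof.* If a breaking map meets $\mathcal U$, its pull-back of $\hat V$ is disconnected. Over $\mathcal U$ it therefore lifts to $[\hat V/\Gamma']$ for a proper subgroup $\Gamma'$ of the Galois group. These finitely many covers and $\mathcal X\setminus\mathcal U$ account for all the points. ∎

The "adequate" pairs in [DY, Conjecture 9.10] have $a=1$. So Corollary B proves the first assertion of that conjecture for all nef pairs. Darda and Yasuda also allow negative values of $c$; such pairs are not nef and are not treated here. We make no claim about the conjectured asymptotic formulas.

### 1.4 Method and tools

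Sengupta [Sen] proves finiteness of rigid covers in three steps. Birkar's theorem bounds the degree. The minimal model program contracts the ramification divisors. Contracted divisors have larger $a$-invariant.

Stabilizers and Campana conditions introduce a boundary that is not nef. For such boundaries the proposition behind the third step fails, as the example after [Sen, Proposition 2.7] shows. We keep the first two steps and show, using derivations, that the contracted divisors cannot move (Lemma 11).

The reduction to rigid fibres follows [LST]. The "types" used below are a valuative form of Yasuda's twisted arcs [Ya]. The cone $\overline{\rm Eff}_{\rm orb}$ of a toric stack was studied in [DY2].

We use the following results over algebraically closed fields of characteristic $0$.

* **(MMP)** [BCHM]. Let $(Z,B)$ be a projective $\mathbb Q$-factorial klt pair with $B$ big. There is a birational contraction $Z\dashrightarrow Z_m$ to a $\mathbb Q$-factorial variety that does not decrease log discrepancies, with the following property. If $K_Z+B$ is not pseudo-effective, $Z_m$ is a Mori fibre space for the pair. Otherwise $K_{Z_m}+B_m\sim_{\mathbb R}\varphi^*A$ for a contraction $\varphi\colon Z_m\to T$ and an ample $A$. In this case push-forward identifies the $\mathbb R$-linear systems, and every member of $|K_Z+B|_{\mathbb R}$ contains all contracted divisors.
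* **(BAB)** [Bi, Theorem 1.1, Corollary 1.2]. Fix $d$ and $\epsilon>0$. The $d$-dimensional projective varieties $P$ with an $\epsilon$-lc pair $(P,B)$ such that either $-(K_P+B)$ is ample, or $K_P+B\sim_{\mathbb R}0$ and $B$ is big, form a bounded family.

We also use Seidenberg's theorem [Sei]: a derivation of a noetherian domain containing $\mathbb Q$ preserves its normalization. Functorial resolution [Te] and standard facts on $\pi_1$ in characteristic $0$ [SGA1] are used freely.

## 2. Objects, types and sections

Rescale the polarization so that $a(\mathcal X)=1$, and fix an $\mathbb R$-divisor representing $L$. It is big on $X$. Indeed, in case (S) we can pull covering families of curves back to a finite cover of $\mathcal X$ by a scheme. By [BDPP], $\overline{\rm Eff}_{\rm orb}$ therefore projects into the pseudo-effective cone.

Write $L\sim_{\mathbb R}A+E_0$ with $A$ ample and $E_0\ge0$. Choose a very ample effective divisor $H$ such that $U_0=X\setminus H$ is smooth and misses the supports of $L$, $E_0$ and $\Delta$. We also require that its preimage $\mathcal U_0\subset\mathcal X$ be a gerbe over $U_0$ and the quotient of a scheme by a finite group.

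Let $n=\dim X$. Let $N$ be a common multiple of the orders of all stabilizers in case (S), and of the $m_i$ in case (C).

### Objects

Let $\kappa\supset F$ be a field. A *$\kappa$-object* $\mathcal G$ consists of an integral subvariety $W\subset X_\kappa$ meeting $U_0$ and a connected finite étale cover $\mathcal G$ of $\mathcal X\times_X\operatorname{Spec}\kappa(W)$. It is a gerbe over a finite extension $\kappa(\mathcal G)$ of $\kappa(W)$. Its dimension is $\dim W$. It *lies over* an open set $U$ if $W$ meets $U$.

The generic gerbe of a test map meeting $\mathcal U_0$ is an $F$-object. We also regard $\mathcal X$ itself as an object in this way.

### Types

Fix an algebraic closure $\mathbb K$ of $\kappa(\mathcal G)$ and a point $x\in\mathcal G(\mathbb K)$. The group $\Pi=\pi_1(\mathcal G,x)$ is an extension of $\operatorname{Gal}(\mathbb K/\kappa(\mathcal G))$ by $\operatorname{Aut}x$. A *type* $\xi$ is a $\Pi$-conjugacy class of pairs $(v,\gamma)$, not both trivial, of the following kind.

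* $v\colon\mathbb K^\times\to\mathbb Q$ is a valuation trivial on $\kappa$. It is either trivial or restricts to $m\operatorname{ord}_E$, where $m\ge1$ is an integer and $E$ is a prime divisor over $\kappa(\mathcal G)$.
* $\gamma\colon\hat{\mathbb Z}(1)\to\Pi$ is a continuous homomorphism preserving $v$, with $\gamma(\zeta)h/h\equiv\zeta^{v(h)} \pmod{\mathfrak m_v}$ for all $h\in\mathbb K^\times$.

If $v$ is trivial, we call $\xi$ *generic*. Otherwise $\xi$ lies *above $E$ with multiplicity* $m=m(\xi)$. Every pair $(E,m)$ occurs, because $\hat{\mathbb Z}(1)$ is free. In case (C) a type is simply a valuation $m\operatorname{ord}_E$.

If $\mathcal G$ maps to a proper stack, then $x$ extends over the valuation ring of $v$, and $\gamma$ acts on its specialization. Thus $\xi$ has a sector in that stack. Define the *cost* $c(\xi)\in[0,\infty]$ as follows.

* In case (S), it is the value of $c$ on the sector of $\xi$ in $\mathcal X$.
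* In case (C), it is $0$ if $v(D_i)\in\{0\}\cup[m_i,\infty)$ for all $i$, and $\infty$ otherwise.

### Sections

Let $\omega$ be a nonzero top-degree form of $\kappa(\mathcal G)/\kappa$, and let $h\in\kappa(\mathcal G)^\times\otimes\mathbb R$. They define an *adjoint function*
$$\ell(v)=m(1+\operatorname{ord}_E\omega)+v(L)+v(h),$$
with $\ell=0$ on the trivial valuation. We call $\ell$ a *section* if
$$\ell(v)+c(\xi)\ge1\quad\text{for all types }\xi=(v,\gamma).$$

A type is *tight* for $\ell$ if equality holds. An object is *rigid* if it has exactly one section. If $\mathcal G$ has a section, a type is *critical* if it is tight for every section, and we put
$$\operatorname{Cl}(\mathcal G)=\frac{\{\text{finitely supported real functions on the critical types}\}}{\{\xi\mapsto v(h)\ :\ h\in\kappa(\mathcal G)^\times\otimes\mathbb R\}}.$$
The functions in the denominator have finite support by Lemma 5 below.

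**Lemma 1.**

(a) *Sections pull back along connected finite étale covers of objects.*

(b) *If $\kappa\subset\kappa'\subset\kappa(\mathcal G)$, then $\mathcal G$ is also a $\kappa'$-object $\mathcal G_{/\kappa'}$. Its types are the types of $\mathcal G$ with $v$ trivial on $\kappa'$, and sections restrict to sections.*

(c) *Let $\mathcal G$ be geometrically connected and $\kappa'/\kappa$ Galois. Then $\mathcal G$ has a section if and only if $\mathcal G\otimes\kappa'$ has one. In that case the critical types of $\mathcal G$ are the Galois orbits of those of $\mathcal G\otimes\kappa'$, and $\operatorname{Cl}(\mathcal G)=\operatorname{Cl}(\mathcal G\otimes\kappa')^{\operatorname{Gal}(\kappa'/\kappa)}$.*

*Proof.* A cover corresponds to an open subgroup of $\Pi$. It preserves costs, and it preserves $m(1+\operatorname{ord}_E\omega)$ by the Hurwitz formula. This gives (a). For (b), divide $\omega$ by a top-degree form of $\kappa'/\kappa$. For (c), every $\gamma$ lands in the geometric fundamental group, and sections and functions can be averaged over their finite Galois orbits. ∎

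The next lemma produces stacky curves with prescribed types.

**Lemma 2.** *Let $\mathcal Y$ be a nice stack over $k$ and $\theta\in\overline{\rm Eff}_{\rm orb}(\mathcal Y)$. Let $\pi\colon Z\to Y$ be a resolution. Let $B\subset Z$ be a reduced divisor whose complement maps isomorphically onto an open set over which $\mathcal Y$ is a gerbe.*

(a) *We have $\theta_s\ge0$ for every sector $s$ dominating $Y$.*

(b) *For each component $E$ of $B$, choose a type above $E$, with sector $s_E$ and multiplicity $m_E$. Let $C$ be the geometric generic member of a covering family of smooth curves on $Z$. Suppose that $C$ meets $B$ transversally, and only over generic points of $B$. Then*
$$\Big(\pi^*\theta_0+\sum_E\frac{\theta_{s_E}}{m_E}E\Big)\cdot C\ge0 .$$

*Proof.* Let $e$ be a multiple of all the $m_E$. Choose a function on $C$ with order $e/m_E$ at the points over $E$ and a simple zero elsewhere. Its $e$-th root defines a connected cover $C'\to C$ with ramification index $m_E$ at every point over $E$.

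Remove from $C'$ the points over $B$, then $j$ further points, and one more point $p_0$. Call the result $C^\circ$. The group $\pi_1(C^\circ)$ is free on a set containing one inertia generator for each puncture other than $p_0$. Lifts $C^\circ\to\mathcal Y$ correspond to splittings of $\pi_1(C^\circ\times_Y\mathcal Y)\to\pi_1(C^\circ)$. We may therefore prescribe a splitting on these generators.

At a point over $E$, the valuation of $C'$ restricts to $m_E\operatorname{ord}_E$ on $k(Z)$, and we use the homomorphism $\gamma$ of the chosen type. At the $j$ further points we use the sector $s$, which is finite étale over the gerbe locus.

The lift extends to a representable map from a root stack of $C'$, and this spreads out to a covering family. Hence
$$e\Big(\pi^*\theta_0+\sum\frac{\theta_{s_E}}{m_E}E\Big)\cdot C+j\theta_s+\theta_{s(p_0)}\ge0 .$$
The last term is bounded. Taking $j=0$ and $e\to\infty$ gives (b). Taking $j\to\infty$ gives (a), where $C$ is a generic complete intersection, or a constant $\mathbb P^1$ if $\dim Y=0$. ∎

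A twisted sector meeting $\mathcal U_0$ dominates $X$ and has age $0$. Applying (a) to $K_{\rm orb}+(L,c)$ gives
$$c(s)\ge1\quad\text{for every twisted sector meeting }\mathcal U_0.\tag{1}$$
In particular, the inequality defining a section always holds at generic types.

## 3. Models

In this section objects are geometrically connected. For a prime divisor $E$ over $\kappa(\mathcal G)$, put
$$t(E)=\max_{\xi\text{ above }E}\frac{1-c(\xi)}{m(\xi)}.$$

**Lemma 3.** *The numbers $t(E)$ lie in a finite subset of $[1/N,1]$ that is independent of $\mathcal G$. If the centre of $E$ on $X$ meets $U_0$, then $t(E)=1$ if and only if the cover $\mathcal G\to\mathcal X\times_X\operatorname{Spec}\kappa(\mathcal G)$ is unramified along $E$.*

*Proof.* If $(v,\gamma)$ has multiplicity $1$, then $(Nv,\gamma^N)$ has cost $0$. So $t(E)\ge1/N$, and the maximum is attained with $m\le N$. This proves the first claim.

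The second claim is trivial in case (C). In case (S), let $\Pi^+\supset\Pi$ be the fundamental group of $\mathcal X\times_X\operatorname{Spec}\kappa(\mathcal G)$, and let $\Sigma\subset\Pi^+$ be the stabilizer. Then $\Pi^+=\Sigma\Pi$.

Since $\mathcal U_0$ is a gerbe, the preimage in $\Pi^+$ of an inertia group of $E$ is a product $\Sigma\times I$. Here $I\cong\hat{\mathbb Z}(1)$ is the subgroup acting trivially on the specialization of $x$. The cover is unramified exactly when $I$ acts trivially on $\Pi^+/\Pi$. As $\Sigma$ centralizes $I$, this means $I\subset\Pi$. Equivalently, some type above $E$ of multiplicity $1$ is untwisted in $\mathcal X$. By (1), this is equivalent to $t(E)=1$. ∎

For a normal projective variety $Z$ with function field $\kappa(\mathcal G)$, put
$$\Delta_Z=\sum_{E\subset Z}(1-t(E))E,\qquad D_\ell=\sum_{E\subset Z}(\ell(\operatorname{ord}_E)-t(E))E .$$
Then $D_\ell=K_Z+\Delta_Z+L_Z+\operatorname{div}h$, where $L_Z$ is the push-forward of the pull-back of $L$. If $\ell$ is a section, then $D_\ell\ge0$.

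Choose a smooth projective $Z_1$ mapping to $X$ and a simple normal crossings divisor $B_1\subset Z_1$ such that $Z_1\setminus B_1$ maps to $U_0$ and the cover of Lemma 3 is étale over $Z_1\setminus B_1$. A *good model* is a log resolution $Z\to Z_1$ such that every divisor exceptional over $Z$ has log discrepancy $>1$ for $(Z_1,(1-\frac1N)B_1)$. Good models exist because this pair is klt. Higher log resolutions are again good.

On a good model, $\Delta_Z$ has simple normal crossings and coefficients at most $1-1/N$, and $L_Z$ is nef and big. Hence there is an effective $\Lambda\sim_{\mathbb R}L_Z$ such that $(Z,\Delta_Z+\Lambda)$ is $\epsilon$-lc, where $\epsilon=1/(2N)$. We apply (MMP) to this pair.

**Lemma 4.** *On a good model, $\ell\mapsto D_\ell$ is a bijection from the sections to $|K_Z+\Delta_Z+L_Z|_{\mathbb R}$. The divisors lying under tight types of a section $\ell$ are exactly the prime divisors of $Z$ not contained in $D_\ell$.*

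*Proof.* If $D_\ell\ge0$, then $K_{Z_1}+(1-\frac1N)B_1+L_{Z_1}+\operatorname{div}h\ge0$. Hence $\ell(\operatorname{ord}_E)>1$ for every $E$ exceptional over $Z$. For divisors on $Z$ use the definition of $t$, and for generic types use (1). ∎

We need a second kind of model to compute $b$.

In case (S), a *model* of $\mathcal G$ is a nice stack $\mathcal Z$ over $\kappa$ with generic gerbe $\mathcal G$, to which $\mathcal G\to\mathcal X$ extends representably. One exists by normalization and functorial resolution. An *orbifold divisor* is a pair $\Theta=(D,(\theta_s))$ with $D$ an $\mathbb R$-divisor on $\mathcal Z$. Its value at a type with sector $s$ is $\Theta(\xi)=v(D)+\theta_s$. Put
$$\Theta_\ell=\big(\operatorname{div}_{\mathcal Z}\omega+L+\operatorname{div}h,\ (\operatorname{age}s-1+c(s))\big).$$
The *basic types* are of two kinds:

* the untwisted type given by a prime divisor of $\mathcal Z$;
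* for each twisted sector $s$, the type $(v_s,\gamma)$, where $v_s$ is the monomial valuation with weights $w_i$ at the generic point of $s$. This valuation is trivial if $s$ is dominant.

In case (C), a model is a good model $Z$. We also allow $X$ as a model of itself. Orbifold divisors are $\mathbb R$-divisors, $\Theta_\ell=D_\ell$, and the basic types are $t(E)^{-1}\operatorname{ord}_E$ for $E\subset Z$.

An orbifold divisor is *effective* if it is nonnegative on the basic types.

**Lemma 5.**

(a) *Evaluation identifies orbifold divisors with finitely supported functions on the basic types. Effective orbifold divisors have classes in $\overline{\rm Eff}_{\rm orb}$. They remain effective under pull-back by morphisms whose image is not contained in $\operatorname{Supp}D$.*

(b) *We have $\Theta_\ell(\xi)=\ell(v)+c(\xi)-1$ for basic $\xi$. In case (S), $\Theta_\ell(\xi)<\ell(v)+c(\xi)-1$ for all other $\xi$.*

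(c) *An adjoint function $\ell$ is a section if and only if $\Theta_\ell$ is effective. In that case all its tight types are basic.*

*Proof.* *Case (S).* The first statement is clear.

Let $\xi$ have sector $s$. In the strict henselization of $\mathcal Z$ at the centre of $v$, choose a regular system of parameters $x_1,\dots,x_q$ consisting of $\gamma$-eigenvectors, with weights $w_i\in[0,1)$. Then $v(x_i)>0$ and $v(x_i)\equiv w_i\pmod{\mathbb Z}$, so $v(x_i)\ge w_i$.

The valuation ideals of $v_s$ are generated by monomials in the $x_i$ with $w_i>0$. Hence $v(D)\ge v_s(D)$ for $D\ge0$, and an effective $\Theta$ is nonnegative at $\xi$. The same computation applies to a type of any stack mapping to $\mathcal Z$, and to a point of a stacky curve. This proves (a).

Let $\alpha(v)$ be the log discrepancy of $v$ on $\mathcal Z$. It is standard that $\alpha(v)\ge\sum v(x_i)$, with equality exactly when $v$ is monomial in the $x_i$. The difference $\ell(v)+c(\xi)-1-\Theta_\ell(\xi)$ equals $\alpha(v)-\operatorname{age}s$ if $s$ is twisted, and $\alpha(v)-1$ otherwise. So it is nonnegative.

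For twisted $s$ it vanishes exactly when all $w_i>0$ and $v$ is monomial with $v(x_i)=w_i$. For untwisted $s$ it vanishes exactly when $q=1$ and $v(x_1)=1$. These are the basic types. This proves (b), and (c) follows.

*Case (C).* Only (c) needs proof, and for good models it is Lemma 4. On $X$, suppose that $D_\ell\ge0$ and that $v$ has cost $0$. Then
$$\ell(v)\ge\alpha'(v)+\sum v(D_i)/m_i,$$
where $\alpha'(v)\in\mathbb Z_{\ge0}$ is the log discrepancy for $(X,\sum D_i)$. Each nonzero term is at least $1$, and some term is nonzero. The sum equals $1$ only for basic $v$. ∎

Models are stable under extension of the base field. So sections extend to every such extension.

## 4. The invariants $a$ and $b$

**Proposition 6.** *Let $\mathcal G$ be a geometrically connected $\kappa$-object with a section. There is a field $\kappa\subset\kappa_1\subset\kappa(\mathcal G)$, algebraically closed in $\kappa(\mathcal G)$, such that $\mathcal G_{/\kappa_1}$ is geometrically rigid and has the same critical types as $\mathcal G$. In particular $\operatorname{Cl}(\mathcal G)=\operatorname{Cl}(\mathcal G_{/\kappa_1})$.*

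*Proof.* First let $\kappa$ be algebraically closed. Apply (MMP) to a good model to obtain $\varphi\colon Z_m\to T$, with generic fibre $P$. By Lemma 4, sections correspond to the divisors $\varphi^*A'$ with $A'\in|A|_{\mathbb R}$.

Suppose $v$ is nontrivial on $\kappa(T)$. Choose one $A'$ missing its centre and another containing it. The second section is strictly larger at $v$, so no type with this $v$ is critical.

Over $\kappa(T)$ or its algebraic closure, a section gives an effective divisor $\sim_{\mathbb R}0$ on $P$. This divisor is zero, so the section is unique. It is therefore the restriction of every section of $\mathcal G$. Thus $\kappa_1=\kappa(T)$ works.

In general, $\bar\kappa(T)$ is Galois-stable by uniqueness of the ample model. Take its invariants and use Lemma 1(c). ∎

We record two facts from this proof, for $\kappa$ algebraically closed. First, by Lemma 4, the divisors lying under critical types are exactly the prime divisors of $P$. Second, $P$ is of Fano type, so $H^i(\mathcal O)=0$ for $i>0$ on its resolutions. If $\mathcal G$ is rigid, then $T$ is a point and $P=Z_m$.

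**Proposition 7.** *Let $\mathcal Y$ be a model of a geometrically connected $F$-object $\mathcal G$, and let $\theta$ be the class of the divisors $\Theta_\ell$. Then $\theta\in\overline{\rm Eff}_{\rm orb}(\mathcal Y)$ if and only if $\mathcal G$ has a section. In that case the minimal face containing $\theta$ is a supported face of codimension $\dim\operatorname{Cl}(\mathcal G)$.*

*Proof.* **Step 1. Every class $\theta'=\theta+\delta\in\overline{\rm Eff}_{\rm orb}$ with $\delta$ small is represented by an effective orbifold divisor.**

By averaging we may work over $k$. A small perturbation of $K_Z+\Delta_Z+L_Z$ is still $\mathbb R$-linearly equivalent to $K_Z$ plus a big klt boundary, because $L_Z$ is nef and big. In case (C) the claim therefore follows from (MMP).

In case (S), take a good model $\pi\colon Z\to Y$ on which all nontrivial $v_s$ are centred at divisors. Choose $B\supset\operatorname{Supp}\Delta_Z$ as in Lemma 2. For $E\subset B$, define $t'(E)$ like $t(E)$, with $c(\xi)+\delta_{s(\xi)}$ in place of $c(\xi)$. Let $\xi_E$ attain this maximum. Since $|t'(E)-t(E)|\le\max|\delta_s|$, (MMP) applies to
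$$D'=K_Z+\sum_{E\subset B}(1-t'(E))E+L_Z+\pi^*\delta_0 .$$

Suppose $D'$ is not pseudo-effective. Take a generic complete intersection curve in the geometric generic fibre of the resulting Mori fibre space. It avoids the locus of codimension at least two where the map back to $Z$ is not an open immersion. So it gives a curve $C$ as in Lemma 2(b) with $D'\cdot C<0$.

By Lemma 5(b), $D'$ exceeds the divisor of Lemma 2(b), formed with $\theta'$ and the $\xi_E$, by an effective divisor supported on $B$. This contradicts Lemma 2(b).

Hence $D'+\operatorname{div}h\ge0$ for some $h$. By Lemma 5(b), the corresponding representative of $\theta'$ is nonnegative on all non-generic basic types. It is nonnegative on generic types by Lemma 2(a). This proves Step 1. Together with Lemma 5, it proves the first assertion.

**Step 2. The map to $\operatorname{Cl}(\mathcal G)$.**

Restriction to the critical types defines a surjection $\rho$ from orbifold divisors to $\operatorname{Cl}(\mathcal G)$. It kills $\Theta_\ell$. Its kernel is spanned by the principal divisors and the non-critical basic types.

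Work over $k$, as Lemma 1(c) permits, and let $P$ be as in Proposition 6. Numerical and $\mathbb R$-linear equivalence agree on $P$ and on its resolutions. Hence $\rho$ factors through $N^1_{\rm orb}$.

Each choice of a critical type $\xi_E$ above every prime divisor $E$ of $P$ defines a linear map
$$\operatorname{Cl}(\mathcal G)\to N^1(P),\qquad u\mapsto\sum_E\frac{u(\xi_E)}{m(\xi_E)}[E].$$
Each generic critical type defines an evaluation map $\operatorname{Cl}(\mathcal G)\to\mathbb R$.

These maps are jointly injective. Indeed, suppose they all kill $u$. Changing the choice at a single $E$ shows that $u(\xi)/m(\xi)$ depends only on $E$. So $u$ comes from a divisor on $P$, and this divisor is principal.

Let $\mathcal C\subset\operatorname{Cl}(\mathcal G)$ be the cone of classes whose images under all these maps are pseudo-effective or nonnegative. It is closed, contains no line, and contains the images of effective orbifold divisors.

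**Step 3. The face.**

For $\eta\in\overline{\rm Eff}_{\rm orb}$, Step 1 applies to $\theta+\varepsilon\eta$ for small $\varepsilon>0$, so $\rho(\eta)\in\mathcal C$. Therefore $\overline{\rm Eff}_{\rm orb}\cap\ker\rho$ is a supported face containing $\theta$.

Conversely, each non-critical basic type is a component of an effective representative of $\theta$. Its class thus lies in every face containing $\theta$. These classes span $\ker\rho$. So the face above is minimal and spans $\ker\rho$. ∎

## 5. Families

Let $S$ be an integral variety over $F$ or $k$, and let $\mathcal G$ be a geometrically connected object over its function field. Spread out a model to a smooth proper family $\mathcal Z\to S$ with $S$ smooth.

In case (S), shrink $S$ so that $J_0\mathcal Z\to S$ is smooth. In case (C), spread out the normal crossings data defining a good model; the defining conditions depend only on multiplicities and incidences. After further shrinking, the fibre $\mathcal Z_\tau$ at each field-valued point $\tau$ is a model of an object $\mathcal G_\tau$.

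**Lemma 8.** *After shrinking $S$, the following hold.*

(a) *Given finitely many distinct sections of $\mathcal G$, they specialize to distinct sections of every $\mathcal G_\tau$.*

(b) *Suppose $\mathcal G$ has a section. There is a connected finite étale cover $S'\to S$ with the following property. If $\mathcal G_\tau$ is geometrically rigid and $\tau\times_SS'$ is connected, then restriction of orbifold divisors induces a surjection $\operatorname{Cl}(\mathcal G)\to\operatorname{Cl}(\mathcal G_\tau)$.*

*Proof.* (a) Spread out the effective divisors $\Theta_\ell$ so that their supports contain no fibre. Stabilizers act trivially in the directions of $S$, so ages are unchanged on fibres. Now apply Lemma 5.

(b) Let $\operatorname{Pic}_{\rm orb}$ denote orbifold divisors modulo principal ones. Restriction from $\mathcal Z$ to the generic fibre $\mathcal Z_\eta$ is surjective on $\operatorname{Pic}_{\rm orb}$, and its kernel comes from $S$. This gives a specialization map
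$$\operatorname{Pic}_{\rm orb}(\mathcal Z_\eta)\to\operatorname{Pic}_{\rm orb}(\mathcal Z_\tau).\tag{2}$$

Shrink $S$ so that the coarse space has a simultaneous resolution, smooth over $S$. We may assume that some fibre is geometrically rigid. Then all resolved fibres have $h^1(\mathcal O)=h^2(\mathcal O)=0$. Their geometric Picard groups therefore form a local system of finitely generated groups with finite monodromy.

Let $S'$ be a Galois cover trivializing this local system and the finite local system of geometric sectors. If $\tau\times_SS'$ is connected, the Galois groups of $\tau$ and $\eta$ have the same invariant Picard classes and the same orbits of sectors. Pushing forward from the resolution shows that (2) is surjective.

The kernel of $\operatorname{Pic}_{\rm orb}(\mathcal Z_\eta)\to\operatorname{Cl}(\mathcal G)$ is spanned by finitely many non-critical basic types. By averaging sections, we find one effective $\Theta_\ell$ having all of them as components. Spread out all its components. Their restrictions to $\mathcal Z_\tau$ are effective, and a positive combination of them is the divisor of a section. So each restriction vanishes on the critical types of $\mathcal G_\tau$. Hence (2) descends to $\operatorname{Cl}$. ∎

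## 6. Finiteness of rigid objects

In this section $\Omega$ ranges over algebraically closed extensions of $k$.

**Theorem 9.** *There are a dense open $U\subset U_0$ and finitely many diagrams $S_i\leftarrow\mathcal P_i\to\mathcal X_k$ of finite type over $k$ with the following properties.*

* *Each $S_i$ is a variety, $\mathcal P_i\to S_i$ is smooth with geometrically connected fibres, and $\mathcal P_i\to\mathcal X_k$ is representable and étale.*
* *Every $\Omega$-object lying over $U$ has a section.*
* *Every rigid $\Omega$-object lying over $U$ is the generic gerbe of a geometric fibre of some $\mathcal P_i\to S_i$.*

Call an $\Omega$-object *Fano* if it has a normal projective birational model $P$ and an effective $\Lambda\sim_{\mathbb R}L_P$ such that $(P,\Delta_P+\Lambda)$ is $\epsilon$-lc and $-(K_P+\Delta_P+\Lambda)$ is ample or $\sim_{\mathbb R}0$. Rigid objects are Fano.

**Lemma 10.** *The Fano objects are bounded. That is, there is a smooth family $\mathcal P\to S$ of finite type over $k$, with geometrically connected fibres and a representable, fibrewise quasi-finite map to $\mathcal U_0$, such that every Fano object is the generic gerbe of a geometric fibre.*

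*Proof.* Let $d=\dim P$. By (BAB), $P$ has a very ample divisor $A$ with $A^d$ and $-K_P\cdot A^{d-1}$ bounded. Hence $\Delta_P$ and $L_P$ have bounded degree. By Lemma 3, so does $\operatorname{Supp}\Delta_P$.

Let $H_P$ be the push-forward of the pull-back of $H$. By the choice of $U_0$, there is a fixed constant $C$ such that $CL_P-H_P$ is pseudo-effective. So $H_P$ has bounded degree.

The affine coordinates of $U_0$ have poles bounded by $H_P$. They therefore define a morphism
$$P^\circ=P\setminus(\operatorname{Sing}P\cup\operatorname{Supp}\Delta_P\cup\operatorname{Supp}H_P)\to U_0 .$$
Its graph has bounded degree, because $H_P$ is contained in a hypersurface section of bounded degree. Thus these morphisms form a bounded family.

By Lemma 3 and purity, the object extends to a finite étale cover of $P^\circ\times_{U_0}\mathcal U_0$ of degree at most $N$. Such covers are bounded as well. Indeed, the fundamental groups of the fibres of a family of finite type are finitely generated, and are locally constant on the strata of a finite stratification. ∎

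**Lemma 11.** *Let $\Omega$ have finite transcendence degree over $k$. Let $\mathcal G$ be a $d$-dimensional $\Omega$-object whose subvariety $W$ dominates $X_k$.*

(a) *$\mathcal G$ has a section.*

(b) *If $\mathcal G$ is rigid, it is defined over an algebraically closed subfield $\Omega_0$ of transcendence degree $n-d$ over $k$.*

*Proof.* (a) By Proposition 7, $\mathcal X$ has a section, given by some $(\omega,h)$. Let $s_1,\dots,s_r$ be a transcendence basis of $\Omega/k$. For $J\subset\{1,\dots,r\}$ of size $r+d-n$, define a $d$-form $\omega_J$ on $W$ by
$$\omega\wedge ds_J=\omega_J\wedge ds_1\wedge\dots\wedge ds_r .$$
Some $\omega_J$ is nonzero.

Descend $\mathcal G$ to a finite extension $\kappa$ of $k(s_1,\dots,s_r)$. Whenever $\omega_J\ne0$, this descent is a finite cover of the object $\mathcal X\otimes k(s_J)$, regarded over the intermediate field $\kappa$. By Lemma 1(a),(b) and extension of the base field, $(\omega_J,h)$ defines a section of $\mathcal G$.

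(b) **Step 1. $W$ descends.** This is the orbifold form of a result on rigid subvarieties in [LT].

By rigidity, the nonzero $\omega_J$ are proportional over $\Omega$. They are, up to a common factor, the Plücker coordinates of the $(r+d-n)$-dimensional subspace
$$\operatorname{Der}(\Omega(W)/k(X))\hookrightarrow\operatorname{Der}(\Omega/k)\otimes_\Omega\Omega(W).$$
So this subspace is defined over $\Omega$.

Thus an $(r+d-n)$-dimensional space of derivations of $\Omega$, extended by zero on $k[U_0]$, preserves the ideal of $W$. These derivations kill the field of definition of $W$. Its algebraic closure $\Omega_0$ therefore has transcendence degree at most $n-d$. Equality holds because $W$ dominates $X_k$.

Let $\mathcal W=\mathcal X\times_X\operatorname{Spec}\Omega(W)$. Choose a good model $W'$ of $\mathcal W$ defined over $\Omega_0$. By (a), $\mathcal W$ has a section $\ell_0$ defined over $\Omega_0$. It pulls back to the unique section of $\mathcal G$.

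Call a prime divisor of $W'$ *constant* if it is defined over $\Omega_0$. Let $P$ be the minimal model of a good model of $\mathcal G$.

**Step 2. Ramification over non-constant divisors is contracted.**

Let $E$ be a prime divisor of $P$. It lies under a tight type $\xi$. The image of $\xi$ is tight for $\ell_0$. So, by Lemma 4, $E$ lies over a prime divisor $B$ of $W'$, with some ramification index $e$.

Suppose $B$ is not constant. Then $\ell_0(\operatorname{ord}_B)=1$, and tightness reads
$$m(\xi)\,e+c(\xi)=1.$$
Hence $e=1$ and $t(E)=1$. A non-constant divisor meets the preimage of $U_0$. So, by Lemma 3, $\mathcal G\to\mathcal W$ is unramified at $E$.

**Step 3. Derivations are regular on $P$.**

Let $\partial\in\operatorname{Der}(\Omega/\Omega_0)$. Extend it to $W'$ using the $\Omega_0$-structure, and then uniquely to $\Omega(\mathcal G)$. Let $E$ and $B$ be as in Step 2.

If $B$ is not constant, then $e=1$, so $\partial$ preserves $\mathcal O_E$. If $B$ is constant, then $\partial$ kills a uniformizer $u$ of $B$. Étale locally, $\mathcal O_E$ is obtained by adjoining $u^{1/e}$, so $\partial$ again preserves $\mathcal O_E$. Since $P$ is normal, $\partial$ preserves the sheaf $\mathcal O_P$.

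**Step 4. Contracted divisors do not move.**

Let $R$ be a divisorial valuation of $\Omega(\mathcal G)$ lying over a prime divisor $B\subset W'$. Suppose that $R$ is not a divisor on $P$. We show that $B$ is constant.

Choose an affine open $\operatorname{Spec}O_1\subset P$ meeting the centre of $R$. Choose an affine open $\operatorname{Spec}O_2\subset W'$, defined over $\Omega_0$, meeting $B$. Let $O$ be the normalization of the ring $O_1O_2\subset\Omega(\mathcal G)$. By Step 3 and Seidenberg's theorem, $\partial$ preserves $O$.

The centre of $R$ on $\operatorname{Spec}O$ dominates $B$, so it has codimension one. Thus $\mathcal O_R$ is a localization of $O$, and $\partial$ preserves it.

The module of differentials $\Omega^1_{\mathcal O_R/O_1}$ has finite length, since the map is birational. It is nonzero, since $R$ is contracted on $P$. As $\partial$ preserves $O_1$, it acts on this module by the Lie derivative. Hence it preserves the annihilator $\mathfrak m_R^j$, where $j\ge1$.

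For a uniformizer $z$ we get $jz^{j-1}\partial z\in\mathfrak m_R^j$, so $\partial\mathfrak m_R\subset\mathfrak m_R$. The ideal of $B$ is therefore stable under all of $\operatorname{Der}(\Omega/\Omega_0)$. So it is defined over $\Omega_0$.

**Conclusion.** If $B$ is not constant, every divisor over it lies on $P$ by Step 4, and is unramified by Step 2. So all branch divisors of $\mathcal G\to\mathcal W$ are constant. By purity, the cover is étale over a dense open set defined over $\Omega_0$. It descends to $\Omega_0$, because $\pi_1$ is invariant under extension of algebraically closed fields of characteristic $0$. ∎

*Proof of Theorem 9.* We first treat the geometric fibres of the family in Lemma 10, by noetherian induction on $S$. We may assume $S$ is integral. It suffices to treat a dense open subset, so we may also replace $S$ by a generically finite cover.

If $\mathcal P$ does not dominate $X$, remove from $U$ the closure of its image and the Galois conjugates of this closure. Otherwise the geometric generic fibre has a section by Lemma 11(a). After shrinking $S$, all fibres have a section by Lemma 8(a). There are now two cases.

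* If the geometric generic fibre has two sections, then after shrinking no fibre is rigid.
* If it is rigid, descend it by Lemma 11(b) and spread it out to a family $\mathcal P_i\to S_i$ of total dimension $n$. This family dominates $\mathcal X_k$, so it is étale over $\mathcal X_k$ after shrinking. After a generically finite base change and shrinking, every fibre of $\mathcal P\to S$ is birational over $\mathcal X$ to a fibre of $\mathcal P_i\to S_i$.

This proves the theorem for Fano objects, and in particular for rigid ones.

It remains to show that every object lying over $U$ has a section. We argue as in [LTT] and [HJ]. If it has none, then by Lemma 4 and (MMP) a good model is birational to a Mori fibre space. The geometric generic fibre is a Fano object over a larger field, and it still lies over $U$. It has no section, because $K_P+\Delta_P+L_P$ is anti-ample. This is a contradiction. ∎

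## 7. Proof of Theorem A

### Construction of the cover

The diagrams of Theorem 9 are defined over a finite extension of $F$. Regard them as diagrams over $F$. We shrink $U$ several times, and write $\mathcal U$ for its preimage in $\mathcal X$.

First make each $\mathcal P_i$ finite étale over $\mathcal U$. Choose a connected Galois cover $V\to\mathcal U$ with group $\Gamma$, such that $V$ is a scheme and splits every $\mathcal P_i$.

Each $\mathcal U$-morphism $V\to\mathcal P_i$ gives a smooth map $V\to S_i$. The relative tangent bundles of these maps form a finite $\Gamma$-stable set $\mathfrak F$ of subbundles of $T_V$. Shrink $U$ so that distinct members of $\mathfrak F$ differ at every point.

Let $\mathcal F\in\mathfrak F$ be $\Gamma$-invariant. The rational functions killed by $\mathcal F$ form a $\Gamma$-stable field, algebraically closed in $F(V)$. After shrinking, we obtain a smooth equivariant map $q\colon V\to Q$ with geometrically integral fibres and $\ker dq=\mathcal F$. We may assume that an element of $\Gamma$ fixing a geometric point of $Q$ acts trivially on $Q$.

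Let $\Gamma_1$ be a normal subgroup of $\Gamma$ acting trivially on $Q$, and put $G=\Gamma/\Gamma_1$. The generic gerbe $\mathcal H$ of $[V/\Gamma_1]$ is a geometrically connected $F(Q)$-object with an action of $G$. We claim that
$$\dim\operatorname{Cl}(\mathcal H)^G\le\dim\operatorname{Cl}(\mathcal X).\tag{3}$$

By Lemma 1, every section of $\mathcal X$ gives a section of $\mathcal H$. So critical types of $\mathcal H$ map to critical types of $\mathcal X$. The fundamental group of $\mathcal H$ is normal in that of the generic gerbe of $\mathcal X$, with quotient $G$. Hence each nonempty fibre of this map on types is a single $G$-orbit. Every $G$-invariant finitely supported function is therefore a pull-back. So $\operatorname{Cl}(\mathcal X)\to\operatorname{Cl}(\mathcal H)^G$ is surjective, which proves (3).

Choose a $G$-equivariant model of $\mathcal H$ by functorial resolution, and apply Lemma 8(b). After shrinking $Q$ equivariantly, and $U$ accordingly, we obtain a cover $Q'\to Q$. We may assume that each $\mathcal H_\tau$ is the generic gerbe of $[V_\tau/\Gamma_1]$.

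There are finitely many pairs $(\mathcal F,\Gamma_1)$. Let $\hat V\to\mathcal U$ be a connected Galois cover dominating $V$ and all the connected covers $V\times_QQ'$.

### The main inequality

Let $\mathcal G$ be a geometrically connected $F$-object lying over $U$. It has a section by Theorem 9 and Lemma 1(c). We show:
$$\text{if }\mathcal G\times_{\mathcal U}\hat V\text{ is connected, then }\dim\operatorname{Cl}(\mathcal G)\le\dim\operatorname{Cl}(\mathcal X).\tag{4}$$

By hypothesis, $\mathcal G\times_{\mathcal U}V=\operatorname{Spec}M$ for a field $M$, and $\mathcal G=[\operatorname{Spec}M/\Gamma]$. Let $y\colon\operatorname{Spec}M\to V$ be the projection. Let $\kappa\subset F(\mathcal G)$ be the field given by Proposition 6, and let $\kappa'$ be its algebraic closure in $M$.

The fixed field of $\Gamma$ in $\kappa'$ is $\kappa$. So $\kappa'/\kappa$ is Galois with group $G=\Gamma/\Gamma_1$, for a normal subgroup $\Gamma_1$.

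The object $\mathcal G_{/\kappa}$ is geometrically rigid. By Theorem 9, it is geometrically the generic gerbe of a fibre of some $\mathcal P_i\to S_i$. Now pull back to $V$, which splits $\mathcal P_i$. We find that $M\otimes_{\kappa'}\bar\kappa$ is the function field of a component of a geometric fibre of one of the maps $V\to S_i$.

In particular, $dy$ maps $\operatorname{Der}(M/\kappa)$ isomorphically onto $y^*\mathcal F$ for some $\mathcal F\in\mathfrak F$. This $\mathcal F$ is unique, since members of $\mathfrak F$ differ at every point. As $y$ is equivariant, $\mathcal F$ is $\Gamma$-invariant. Let $q\colon V\to Q$ be the associated map.

Functions pulled back by $q\circ y$ are killed by $\operatorname{Der}(M/\kappa)$. So $q\circ y$ factors through an equivariant point $\tau\colon\operatorname{Spec}\kappa'\to Q$. The group $\Gamma_1$ fixes this point, so it acts trivially on $Q$.

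The fibre $V_\tau$ is geometrically integral, and it contains the component found above, which has the same dimension. Hence $M=\kappa'(V_\tau)$. We obtain a $G$-equivariant identification
$$\mathcal G_{/\kappa}\otimes_\kappa\kappa'=[\operatorname{Spec}M/\Gamma_1]=\mathcal H_\tau .$$

Since $\hat V$ dominates $V\times_QQ'$, the scheme $\tau\times_QQ'$ is connected. Lemma 8(b) gives a surjection $\operatorname{Cl}(\mathcal H)\to\operatorname{Cl}(\mathcal H_\tau)$. It is $G$-equivariant, because the model and $\tau$ are. Using Proposition 6, Lemma 1(c) and (3), we get
$$\dim\operatorname{Cl}(\mathcal G)=\dim\operatorname{Cl}(\mathcal H_\tau)^G\le\dim\operatorname{Cl}(\mathcal H)^G\le\dim\operatorname{Cl}(\mathcal X).$$
This proves (4).

### Conclusion

Let $f\colon\mathcal Y\to\mathcal X$ be a test map meeting $\mathcal U$, with generic gerbe $\mathcal G$. Since $\mathcal Y$ is normal, its pull-back of $\hat V$ is connected if and only if that of $\mathcal G$ is. By Proposition 7, $b(\mathcal X)=\dim\operatorname{Cl}(\mathcal X)$.

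*Case (S).* The stack $\mathcal Y$ is a model of $\mathcal G$, and $\mathcal G$ has a section. By Proposition 7, $a(\mathcal Y)\le1$. If equality holds, the same proposition gives $b(\mathcal Y)=\dim\operatorname{Cl}(\mathcal G)$. Now apply (4).

*Case (C).* Since $f$ is an orbifold morphism, a valuation of cost $0$ for $(Y,\Delta_Y)$ has cost $0$ for $(X,\Delta)$. So every section of $\mathcal G$ is also a section for the cost function of $(Y,\Delta_Y)$. This gives $a(Y,\Delta_Y)\le1$.

Suppose equality holds. Every critical type of $(Y,\Delta_Y)$ is critical for $\mathcal G$, so the space $\operatorname{Cl}$ of $(Y,\Delta_Y)$ is a quotient of $\operatorname{Cl}(\mathcal G)$. Proposition 7, applied with $(Y,\Delta_Y)$ in place of $(X,\Delta)$, gives $b(Y,\Delta_Y)\le\dim\operatorname{Cl}(\mathcal G)$. Again (4) finishes the proof. ∎
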